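\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Fractal uncertainty for sets without orthogonal subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a fractal uncertainty principle for any two sets in $\R^d$ such that, for every subspace $V$, either the first is porous along $V$ or the second is porous along $V^\perp$. This is needed at only a positive fraction of scales, and it is the exact condition for an estimate uniform under dilations. Such a criterion was previously known only for discrete Cantor sets. The proof combines a Holmgren type uniqueness theorem with Alexandrov's theorem on convex functions. The result resolves a problem posed by Cohen and gives spectral gaps for hyperbolic manifolds.
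\end{abstract}
\maketitle

\section{Introduction}

\subsection{Fractal uncertainty for Cantor sets}
A fractal uncertainty principle (FUP) is a power saving bound for the mass of a function near one fractal set, given that its Fourier transform lives near another. Dyatlov and Zahl \cite{DZ} introduced these bounds to study spectral gaps, and Bourgain and Dyatlov \cite{BD} proved one for porous subsets of $\R$. In higher dimensions there is an obstruction: Lebesgue measure on a subspace $V$ transforms into Lebesgue measure on $V^\perp$. For discrete Cantor sets this is known to be the only obstruction.

Write $\Z_N=\Z/N\Z$ and $\T^d=\R^d/\Z^d$, and let $\mc F$ be the unitary Fourier transform on $\ell^2(\Z_N^d)$. A nonempty alphabet $\mc A\subsetneq\{0,\dots,M-1\}^d$ determines iterates and a limiting Cantor set,
\[
\mc X_k=\Big\{\sum_{j=0}^{k-1}a_jM^j: a_j\in\mc A\Big\}\subset\Z_{M^k}^d,\qquad
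\mb X=\Big\{\sum_{j\ge1}a_jM^{-j}: a_j\in\mc A\Big\}\subset\T^d .
\]
Let $\mc Y_k$ and $\mb Y$ come from a second alphabet.

\begin{theorem}[\cite{DJ,C1,LZ}]\label{thm:cantor}
The bound $\|1_{\mc Y_k}\mc F1_{\mc X_k}\|_{2\to2}\lesssim M^{-k\beta}$ holds for some $\beta>0$ if and only if there is no subspace $V$ such that $\mb X$ contains a translate of $V$ and $\mb Y$ contains a translate of $V^\perp$.
\end{theorem}

This is due to Dyatlov and Jin for $d=1$, to Cohen for $d=2$, and to Li and Zhang for $d\ge3$. The last two proofs count torsion points on algebraic varieties. They depend on the finite group $\Z_N^d$ and on exact self-similarity.

For general sets in $\R^d$, Cohen \cite{C2}, building on Han and Schlag \cite{HS}, proved an FUP when one set is porous on balls and the other is porous on all lines. In \cite[Appendix B]{C1} he posed the problem of replacing this hypothesis by one about pairs of orthogonal subspaces. Li and Zhang \cite[\S1.1]{LZ} also list an FUP under symmetric hypotheses as open. We solve this problem in every dimension.

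\subsection{Fractal uncertainty for general sets}
On $\R^d$ we use
\[
\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx,\qquad \mc F_hf(\xi)=h^{-d/2}\hat f(\xi/h).
\]
We write $B_r$ for the closed ball of radius $r$ about $0$, and $X(r)=\{x:\dist(x,X)\le r\}$. The sets $X,Y$ are always nonempty and may be unbounded. Subspaces include $\{0\}$ and $\R^d$.

\begin{definition}
A set $X\subset\R^d$ is \emph{$\nu$-porous along $V$ at scale $r$} if for every $x\in\R^d$ there is $v\in V\cap B_r$ with $\dist(x+v,X)\ge\nu r$.

A scale $r$ is \emph{$\nu$-good for $(X,Y,h)$} if for every subspace $V\subset \R^d$, either $X$ is $\nu$-porous along $V$ at scale $r$, or $Y$ is $\nu$-porous along $V^\perp$ at scale $h/r$.
\end{definition}

\begin{theorem}[FUP without orthogonal subspaces]\label{thm:main}
For $d\ge1$ and $\nu,\theta\in(0,1]$ there are $\beta,C>0$ with the following property. Let $X,Y\subset\R^d$ and $0<h<1$. If at least $\theta\log_2(1/h)$ of the dyadic scales $r=2^{-j}\in[h,1]$ are $\nu$-good for $(X,Y,h)$, then
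\begin{equation}\label{eq:fup}
\|1_{Y(h)}\,\mc F_h\,1_{X(h)}\|_{2\to2}\le Ch^\beta .
\end{equation}
\end{theorem}

If $X$ is porous on balls and $Y$ is porous on lines, then all scales are good: use $X$ when $V=\R^d$ and $Y$ otherwise. So Theorem \ref{thm:main} contains the FUPs of \cite{BD,C2}, and its proof does not use them.

The hypothesis is sharp in the following sense. Say that $X$ \emph{asymptotically contains} $V$ if for every $\nu>0$ there is a scale $r>0$ at which $X$ is not $\nu$-porous along $V$.

\begin{theorem}\label{thm:iff}
For arbitrary $X,Y\subset\R^d$ let
\[
\omega(h)=\sup_{a,b>0}\|1_{(bY)(h)}\,\mc F_h\,1_{(aX)(h)}\|_{2\to2},\qquad 0<h<1.
\]
If for some subspace $V$ the set $X$ asymptotically contains $V$ and $Y$ asymptotically contains $V^\perp$, then $\omega\equiv1$. Otherwise $\omega(h)\lesssim h^\beta$ for some $\beta>0$.
\end{theorem}

We also get a criterion involving only dimensions. Say that $X$ has \emph{dimension at most $\delta$ with constant $C_0$} if, for $h\le s\le r\le1$, the part of $X$ in any ball of radius $r$ can be covered by $C_0(r/s)^\delta$ balls of radius $s$. Ahlfors--David $\delta$-regular sets have this property.

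\begin{corollary}\label{cor:dim}
Let $X,Y$ have dimensions at most $\delta_X,\delta_Y$ with constant $C_0$. If
\[
\lfloor\delta_X\rfloor+\lfloor\delta_Y\rfloor<d,
\]
then \eqref{eq:fup} holds with $\beta,C>0$ depending only on $d,\delta_X,\delta_Y,C_0$.
\end{corollary}

The pairs $X=V$, $Y=V^\perp$ show that this range cannot be enlarged. The volume bound gives \eqref{eq:fup} for $\delta_X+\delta_Y<d$, and Backus, Leng and Tao \cite{BLT} improved its exponent. Cladek and Tao \cite{CT} treated odd $d$ and dimensions very close to $d/2$, and \cite{C2} applies when one dimension is less than $1$. In $\R^3$, for example, Corollary \ref{cor:dim} covers all $\delta_X,\delta_Y<2$.

Finally we return to $\Z_N^d$. The \emph{drawing} of $\mc X\subset\Z_N^d$ is the periodic set $\{x/N:x\in\Z^d,\ x\bmod N\in\mc X\}\subset\R^d$. For a closed set $\mb X\subset\T^d$ let $X_N=\{x\in\Z_N^d:\dist(x/N,\mb X)\le\sqrt d/N\}$.

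\begin{corollary}\label{cor:disc}
\begin{enumerate}
\item[(a)] If the drawings of $\mc X,\mc Y\subset\Z_N^d$ satisfy the hypothesis of Theorem \ref{thm:main} with $h=1/N$, then $\|1_{\mc Y}\mc F1_{\mc X}\|_{2\to2}\lesssim_{d,\nu,\theta} N^{-\beta}$.
\item[(b)] Let $\mb X,\mb Y\subset\T^d$ be nonempty and closed, with $M\mb X\subset\mb X$ and $M'\mb Y\subset\mb Y$ for some integers $M,M'\ge2$. If $\mb X$ and $\mb Y$ contain translates of $V$ and $V^\perp$ for some subspace $V$, then $\|1_{Y_N}\mc F1_{X_N}\|_{2\to2}=1$ for all $N$. Otherwise this norm is $O(N^{-\beta})$ for some $\beta>0$.
\end{enumerate}
\end{corollary}

Since $\mc X_k\subset X_{M^k}$, part (b) includes the estimate in Theorem \ref{thm:cantor}.

\begin{remark}
Our proof uses compactness and gives no value for $\beta$. See \cite{JZZ1} for explicit exponents in the line porous case. The papers \cite{JZZ2,LZ} also treat self-affine Cantor sets, with a different base in each coordinate. We do not recover that variant.
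\end{remark}

\subsection{Sketch of the argument}
Bourgain and Dyatlov's iteration reduces an FUP to gaining a fixed factor over a bounded block of scales. If there is no such gain, we take a limit of near extremizers, each recentered at a suitable point of phase space. The limit is a nonzero tempered distribution $u$ such that $X=\supp u$ and $Y=\supp\hat u$ have infinitely many good scales. Two steps show that this is impossible.

First, let $x\in X$ be a point nearest to $p\in\R^d$, so that $\eta=p-x$ is a normal to $X$. We show that $\dist(R\eta,Y)=o(R)$ as $R\to\infty$. Thus, seen from far away, $Y$ contains every normal to $X$.

Second, we vary $p$. By Alexandrov's theorem the map $p\mapsto x$ is differentiable at some point, with a symmetric derivative $A$. There the derivative of $p\mapsto\eta$ is $I-A$. So $X$ contains the range of $A$ to first order, and the set of normals contains the kernel of $A$ to first order. These two subspaces are orthogonal complements.

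\subsection{An application to quantum chaos}
Let $\Gamma\backslash\mathbb H^{d+1}$ be a convex co-compact hyperbolic manifold with limit set $\Lambda\subset\mathbb S^d$. Its resonances are the poles of the meromorphic continuation of $(-\Delta-d^2/4-\lambda^2)^{-1}$ from the upper half plane.

\begin{theorem}\label{thm:gap}
If $\Lambda$ contains no round sphere of dimension $\lceil d/2\rceil$, then for some $\beta>0$ there are only finitely many resonances with $\operatorname{Im}\lambda>-\beta$.
\end{theorem}

For $d=1$ this is the theorem of \cite{BD}. For $d=2$ the hypothesis amounts to line porosity, the setting of \cite{C2,JZZ1}. For $d\ge3$ the limit set may contain circles. In particular, the gap holds for every convex co-compact hyperbolic $4$-manifold with $\dim\Lambda<2$.

\subsection{Organization}
Section \ref{sec:1d} contains an estimate in one complex variable. In \S\ref{sec:multi} we state the main lemma and deduce Theorem \ref{thm:main}, and in \S\ref{sec:lemma} we prove the main lemma. The other results are derived in \S\ref{sec:loose}.

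\section{The one variable argument}\label{sec:1d}

The following lemma is the only complex analysis we need. Write $\zeta=s+it$ and $s_+=\max(s,0)$.

\begin{lemma}\label{lem:sub}
For $0<\delta\le1/2$ there is $c=c(\delta)>0$ such that the following holds. Let $v$ be subharmonic, or identically $-\infty$, near the rectangle $\{|s|\le1,\ |t|\le2\}$. Suppose that
\[
v(s+it)\le t^2-s_+^2\ \text{ on the rectangle},\qquad v(it)\le t^2-\delta^2\ \text{ for }|t+1|\le\delta .
\]
Then $v(0)\le-c$.
\end{lemma}

\begin{proof}
The subharmonic function $\tilde v=v+\operatorname{Re}\zeta^2=v+s^2-t^2$ is at most $s^2$ on the rectangle and at most $0$ on its right half. Let $H$ be harmonic in $(0,1)\times(-2,2)$, with continuous boundary values equal to $\delta(\delta-|t+1|)_+$ on the side $s=0$ and to $0$ on the other sides. By the maximum principle, $\tilde v\le-H$ on the right half.

The function $H$ is positive inside and vanishes on $\{s=0,\ |t|\le1/2\}$. By reflection it is smooth up to the boundary near $0$, and Hopf's lemma gives $\partial_sH(0)>0$. Hence $H\ge c_1s$ for $s\ge0$ and $|\zeta|\le\rho_0$, where $c_1,\rho_0>0$ depend only on $\delta$. Averaging over the circle of radius $\rho\le\rho_0$ gives
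\[
v(0)=\tilde v(0)\le\rho^2-c_1\rho/\pi .
\]
The right side is negative for small $\rho$.
\end{proof}

\begin{remark}
This use of the maximum principle comes from the proof of Kashiwara's watermelon theorem by Gaussian transforms. See Sj\"ostrand \cite{Sj} and the account in \cite{DKSU}.
\end{remark}

\section{The multiscale argument}\label{sec:multi}

Theorem \ref{thm:main} rests on the following qualitative statement, which involves no porosity assumption.

\begin{lemma}[Main lemma]\label{lem:main}
Let $u$ be a nonzero tempered distribution on $\R^d$, with $X=\supp u$ and $Y=\supp\hat u$. There is a subspace $V$ with the following property. For every $\eps>0$ and all sufficiently small $r>0$, there are $x,\xi\in\R^d$ such that
\[
x+(V\cap B_r)\subset X(\eps r),\qquad \xi+(V^\perp\cap B_{1/r})\subset Y(\eps/r).
\]
\end{lemma}

\subsection{Lemmas on porosity and scales}
Porosity along $V$ is unchanged by translating the set, or by dilating the set and the scale together. It passes to subsets and to subspaces containing $V$. If $X$ is $\nu$-porous along $V$ at scale $r$ and $s\le\nu r/2$, then $X(s)$ is $\nu/2$-porous along $V$ at scale $r$. We use these facts without comment.

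\begin{lemma}\label{lem:unif}
Let $I\subset(0,\infty)$. Suppose that for each subspace $V$ there is $\nu>0$ such that $X$ is $\nu$-porous along $V$ at all scales in $I$, or $Y$ is $\nu$-porous along $V^\perp$ at all scales in $I$. Then $\nu$ can be chosen independent of $V$.
\end{lemma}

\begin{proof}
Let $P_V$ be the orthogonal projection onto $V$. If $\|P_V-P_{V'}\|\le\nu/2$, then replacing $v$ by $P_{V'}v$ shows that $\nu$-porosity along $V$ implies $\nu/2$-porosity along $V'$. The same holds for $V^\perp$ and $V'^\perp$. The space of subspaces is compact, so finitely many of these neighborhoods cover it.
\end{proof}

The next lemma is due to Pliss \cite{P}.

\begin{lemma}\label{lem:pliss}
Let $\tau>0$ and $G\subset\{1,\dots,n\}$ with $|G|\ge2\tau n$. Then at least $\tau n$ integers $a\in[0,n)$ satisfy
\begin{equation}\label{eq:pliss}
|G\cap(a,a+k]|\ge\tau k\quad\text{for all integers }1\le k\le n-a .
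\end{equation}
\end{lemma}

\begin{proof}
Put $S(k)=|G\cap(0,k]|-\tau k$. Then $S(0)=0$, $S(n)\ge\tau n$, and $S(k+1)\le S(k)+1$. For an integer $0\le m<\tau n$, let $a$ be the largest index with $S(a)\le m$. Then $a<n$ and $S(a+k)>S(a)$ for $k\ge1$, which gives \eqref{eq:pliss}. Also $m-1<S(a)\le m$, so different $m$ give different $a$.
\end{proof}

\subsection{A gain on one block of scales}
We now turn Lemma \ref{lem:main} into an estimate. Compactness was used to prove uniqueness estimates of a related kind by Jaye and Mitkovski \cite{JM}. Here we must recenter in position and frequency at once, so that the limit is not zero.

\begin{proposition}\label{prop:block}
Given $d$ and $\nu,\tau>0$, there is an integer $L\ge1$ with the following property. Let $X,Y\subset\R^d$, and let $G$ be the set of $j\ge1$ such that $2^{-j}$ is $\nu$-good for $(X,Y,1)$. Suppose that $|G\cap(0,k]|\ge\tau k$ for $k=1,\dots,L$. Then for $f\in L^2(\R^d)$,
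\[
\supp\hat f\subset Y(1)\quad\Longrightarrow\quad\|f\|_{L^2(\R^d\setminus X(2^{-L}))}\ge L^{-1}\|f\|_2 .
\]
\end{proposition}

\begin{proof}
Suppose that for every $L$ there is a counterexample $X_L,Y_L,G_L,f_L$, with $\|f_L\|_2=1$. Let $e_L$ be the restriction of $f_L$ to $\R^d\setminus X_L(2^{-L})$, extended by zero. Then $\|e_L\|_2<1/L$.

\textbf{Step 1: recentering.} For $z=(x,\xi)\in\R^{2d}$ let
\[
Wf(z)=2^{d/4}\int f(t)e^{-\pi|t-x|^2}e^{-2\pi i\xi\cdot t}\,dt .
\]
The map $W$ is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$, and it is continuous between Schwartz spaces. Translating or modulating $f$ translates $|Wf|$. Let $w(z)$ be the multiple of $(1+|z|)^{-2d-1}$ with integral $1$, and put $F_L=|Wf_L|^2+L^2|We_L|^2$. Then
\[
\int F_L*w=\int F_L<2=2\int|Wf_L|^2 .
\]
So there is a point $z_L=(x_L,\xi_L)$ with $(F_L*w)(z_L)<2|Wf_L(z_L)|^2$.

Replace $f_L(t)$ by a constant multiple of $e^{-2\pi i\xi_L\cdot t}f_L(t+x_L)$, and do the same to $e_L$. Replace $X_L,Y_L$ by $X_L-x_L$, $Y_L-\xi_L$. This does not change $G_L$. With the right constant,
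\begin{equation}\label{eq:norm}
Wf_L(0)=1,\qquad\int\big(|Wf_L|^2+L^2|We_L|^2\big)\,w\le2 .
\end{equation}

\textbf{Step 2: the limit.} For a Schwartz function $\phi$ we have $\langle f,\phi\rangle=\langle Wf,W\phi\rangle$, and $\|w^{-1/2}W\phi\|_2$ is a continuous seminorm of $\phi$. So \eqref{eq:norm} shows that $e_L\to0$ in $\mc S'$. Pass to a subsequence along which $Wf_L$ converges weakly in $L^2(w\,dz)$. Then $f_L$ converges in $\mc S'$ to some $u$, and $u\ne0$ because $Wf_L(0)=1$. Pass to a further subsequence along which $1_{G_L}$ converges pointwise to some $1_G$. Then $|G\cap(0,k]|\ge\tau k$ for all $k$, so $G$ is infinite.

Let $X=\supp u$ and $Y=\supp\hat u$. If $x\in X$, then $\dist(x,X_L)\to0$. Otherwise $f_L=e_L$ on a fixed ball about $x$ for infinitely many $L$, and $u$ would vanish on that ball. In the same way, $\limsup\dist(\xi,Y_L)\le1$ for $\xi\in Y$. Distance functions are $1$-Lipschitz, so uniformly for $p$ in a compact set,
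\begin{equation}\label{eq:dist}
\begin{split}
\dist(p,X_L)&\le\dist(p,X)+o(1),\\
\dist(p,Y_L)&\le\dist(p,Y)+1+o(1).
\end{split}
\end{equation}

\textbf{Step 3: a good scale fails.} Apply Lemma \ref{lem:main} to $u$ with $\eps=\nu/2$. Choose $j\in G$ so large that its conclusion holds for $r=2^{-j}$, and that $\nu/(2r)>1$. By \eqref{eq:dist}, for large $L$ every point of $x+(V\cap B_r)$ is at distance less than $\nu r$ from $X_L$. Likewise every point of $\xi+(V^\perp\cap B_{1/r})$ is at distance less than $\nu/r$ from $Y_L$. Thus $j\notin G_L$ for large $L$, which contradicts $j\in G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} assuming Lemma \ref{lem:main}}
The iteration below is that of Bourgain and Dyatlov \cite{BD}, run along the scales supplied by Lemma \ref{lem:pliss}.

\begin{proof}
Let $Y^*=h^{-1}Y$. A scale is good for $(X,Y,h)$ exactly when it is good for $(X,Y^*,1)$. Taking adjoints, we must show that
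\[
\supp\hat f\subset Y^*(1)\quad\Longrightarrow\quad\|f\|_{L^2(X(h))}\le Ch^\beta\|f\|_2 .
\]
Let $n=\lfloor\log_2(1/h)\rfloor$. We may assume $n\ge2/\theta$, since the norm in \eqref{eq:fup} is at most $1$. The set $G$ of $j\in\{1,\dots,n\}$ with $2^{-j}$ good has $|G|\ge\theta n-1\ge2\tau n$, where $\tau=\theta/4$. Take $L$ from Proposition \ref{prop:block}.

Suppose that $a\le n-L$ satisfies \eqref{eq:pliss}, and put $\rho_a=2^{-a-L}$. Proposition \ref{prop:block} applies to the sets $2^aX$ and $2^{-a}Y^*$. After rescaling it says that
\begin{equation}\label{eq:step}
\supp\hat g\subset Y^*(2^a)\quad\Longrightarrow\quad\|g\|_{L^2(\R^d\setminus X(\rho_a))}\ge L^{-1}\|g\|_2 .
\end{equation}

Fix a Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and $\supp\hat\varphi\subset B_1$. Choose an integer $K\ge2$ so large that $\eps=\int_{|x|>2^{K-2}}\varphi$ satisfies
\[
\eps\le\tfrac12,\qquad\gamma:=(1-\eps)^{-1}\big(1-\tfrac34L^{-2}\big)^{1/2}<1 .
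\]
Let $\Psi_a$ be the convolution of $1_{X(\rho_a/2)}$ with $\lambda^d\varphi(\lambda\,\cdot)$, where $\lambda=2^K/\rho_a$. Then $0\le\Psi_a\le1$ and
\[
\Psi_a\ge1-\eps\text{ on }X(\rho_a/4),\qquad\Psi_a\le\eps\text{ outside }X(\rho_a),\qquad\supp\hat\Psi_a\subset B_{2^{a+L+K}} .
\]
Put $D=L+K+1$. If $\supp\hat g\subset Y^*(2^a)$, these properties and \eqref{eq:step} give
\begin{equation}\label{eq:gain}
\|\Psi_ag\|_2^2\le\big(1-\tfrac34L^{-2}\big)\|g\|_2^2,\qquad\supp\widehat{\Psi_ag}\subset Y^*(2^{a+D}).
\end{equation}

By Lemma \ref{lem:pliss} we can choose $0\le a_1<\dots<a_m\le n-D$ satisfying \eqref{eq:pliss}, with $a_{i+1}\ge a_i+D$ and $m\ge\tau n/D-1$. Each has $h\le\rho_{a_i}/4$, so $\Psi_{a_i}\ge1-\eps$ on $X(h)$. Applying \eqref{eq:gain} $m$ times,
\[
\|f\|_{L^2(X(h))}\le(1-\eps)^{-m}\|\Psi_{a_m}\cdots\Psi_{a_1}f\|_2\le\gamma^m\|f\|_2 .
\]
This proves the theorem with $\beta=\tau D^{-1}\log_2(1/\gamma)$.
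\end{proof}

\section{Proof of the main lemma}\label{sec:lemma}

In this section $u\ne0$ is a tempered distribution, $X=\supp u$ and $Y=\supp\hat u$.

\subsection{Normals to the support}

\begin{proposition}\label{prop:normal}
If $x_0\in X$ is a point of $X$ nearest to $x_0+\eta$, then $\dist(\eta,R^{-1}Y)\to0$ as $R\to+\infty$.
\end{proposition}

For $d=1$ this is a form of Beurling's gap theorem \cite[Chapter VII]{K}. In general it is a variant of the microlocal Holmgren theorem \cite[Theorem 8.5.6]{H}, which places normals to the support in the analytic wave front set. Alon and Kummer \cite[\S3]{AK} prove a related statement for measures. We need convergence along all $R$, and not just along a sequence depending on $\eta$, because many normals must be seen at the same scale.

For $R\ge1$ and $z\in\C^d$ define the entire function
\begin{equation}\label{eq:U}
U_R(z)=u_t\big(R^{d/2}e^{-\pi R(z-t)^2}\big)=\hat u_\xi\big(e^{2\pi iz\cdot\xi-\pi|\xi|^2/R}\big).
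\end{equation}
Here the subscript is the variable in which the distribution acts, and $z^2=\sum z_j^2$. On $\R^d$, $U_R$ is the convolution of $u$ with an approximate identity, so $U_R\to u$ in $\mc S'$.

\begin{lemma}\label{lem:gauss}
As $R\to\infty$, uniformly for $z=x+iy$ in a compact set,
\[
\frac{\log|U_R(z)|}{\pi R}\le|y|^2-\max\big\{\dist(x,X),\ \dist(-y,R^{-1}Y)\big\}^2+o(1).
\]
\end{lemma}

\begin{proof}
Fix $\alpha>0$. There is a function with bounded derivatives of all orders that equals $1$ near $X$ and is supported in $X(\alpha)$. Multiplying test functions by it gives, for some $m$,
\[
|u(\phi)|\le C_\alpha\sup_{t\in X(\alpha)}\ \max_{|\mu|\le m}(1+|t|)^m|\partial^\mu\phi(t)| .
\]
The same bound holds for $\hat u$ and $Y$.

The two exponentials in \eqref{eq:U} have modulus $e^{\pi R(|y|^2-\ell^2)}$, where $\ell=|x-t|$ for the first and $\ell=|y+\xi/R|$ for the second. For bounded $z$, the prefactor, the derivatives and the weight contribute at most
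\[
CR^{m+d}(1+\ell)^{2m}\le C'R^{m+d}e^{\pi\ell^2}.
\]
For $t\in X(\alpha)$ we have $\ell\ge\dist(x,X)-\alpha$, and for $\xi\in Y(\alpha)$ we have $\ell\ge\dist(-y,R^{-1}Y)-\alpha$. So if $\Delta$ denotes either distance,
\[
|U_R(z)|\le C_\alpha' R^{m+d}\exp\big(\pi R|y|^2-\pi(R-1)(\Delta-\alpha)_+^2\big).
\]
Both distances are bounded for bounded $z$ and $R\ge1$. Take logarithms, then let $R\to\infty$ and $\alpha\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
The case $\eta=0$ is trivial, since $Y$ is nonempty. Let $\eta\ne0$, and suppose that $\dist(\eta,R^{-1}Y)\ge2\delta|\eta|$ along a sequence $R\to\infty$, with $0<\delta\le1/2$. Let $c=c(\delta)$ be as in Lemma \ref{lem:sub}. For $x\in\R^d$ with $|x-x_0|\le c|\eta|/8$, consider
\[
v(\zeta)=\frac{\log|U_R(x+\zeta\eta)|}{\pi R|\eta|^2}-\frac c2,\qquad\zeta=s+it .
\]
Since $\dist(x_0+\eta,X)=|\eta|$, we have $\dist(x_0+s\eta,X)\ge s_+|\eta|$ for $|s|\le1$. Therefore
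\[
\dist(x+s\eta,X)^2\ge(s_+^2-c/4)|\eta|^2\quad\text{for }|s|\le1 .
\]
For $|t+1|\le\delta$ we have $\dist(-t\eta,R^{-1}Y)\ge\delta|\eta|$.

By Lemma \ref{lem:gauss}, $v$ satisfies both hypotheses of Lemma \ref{lem:sub} for all large $R$ in the sequence, uniformly in $x$. So $v(0)\le-c$, which means
\[
|U_R(x)|\le e^{-c\pi R|\eta|^2/2}\quad\text{for }|x-x_0|\le c|\eta|/8 .
\]
Letting $R\to\infty$ shows that $u$ vanishes near $x_0$. This contradicts $x_0\in X$.
\end{proof}

\subsection{Differentiating the nearest point map}
We use the following theorem of Alexandrov; see \cite[\S6.4]{EG}.

\begin{theorem}\label{thm:alex}
If $g:\R^d\to\R$ is convex, then for almost every $p$ there is a symmetric matrix $A$ such that
\[
g(p+q)=g(p)+\nabla g(p)\cdot q+\tfrac12Aq\cdot q+o(|q|^2)\quad\text{as }q\to0 .
\]
\end{theorem}

Its application to nearest points is classical, and uses the convex function of Asplund \cite{As}.

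\begin{proof}[Proof of Lemma \ref{lem:main}]
The function
\[
g(p)=\max_{x\in X}\big(x\cdot p-\tfrac12|x|^2\big)=\tfrac12|p|^2-\tfrac12\dist(p,X)^2
\]
is finite and convex. Fix $p$ and $A$ as in Theorem \ref{thm:alex}. For each $q$ choose a point $x(q)\in X$ nearest to $p+q$. It attains the maximum defining $g(p+q)$, so
\[
x(q)\cdot k\le g(p+q+k)-g(p+q)\quad\text{for all }k\in\R^d .
\]
Taking $q=0$ gives $x(0)=\nabla g(p)$. Now fix $0<\lambda<1$ and take $|k|=\lambda|q|$. The expansion of $g$ gives
\[
\big(x(q)-x(0)-Aq\big)\cdot k\le\tfrac12\|A\|\lambda^2|q|^2+o(|q|^2).
\]
Maximizing over the direction of $k$, we get $|x(q)-x(0)-Aq|\le\frac12\|A\|\lambda|q|+o(|q|)$. Since $\lambda$ is arbitrary,
\begin{equation}\label{eq:diff}
x(q)=x(0)+Aq+o(|q|).
\end{equation}

Let $V$ be the range of $A$. By symmetry, $V^\perp=\ker A$. Each $v\in V$ equals $Aq$ for some $q$ with $|q|\lesssim|v|$. So \eqref{eq:diff} gives $\dist(x(0)+v,X)=o(|v|)$ for $v\in V$. This is the first inclusion.

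For the second, put $\eta(q)=p+q-x(q)$. If $q\in V^\perp$, then \eqref{eq:diff} gives $\eta(q)=\eta(0)+q+o(|q|)$. Given $\eps$, fix $\sigma>0$ such that
\[
|\eta(q)-\eta(0)-q|\le\eps\sigma/2\quad\text{for }q\in V^\perp\cap B_\sigma .
\]
Proposition \ref{prop:normal} applies to each $\eta(q)$. Hence for every $q$ in this disc,
\[
\limsup_{R\to\infty}\dist(\eta(0)+q,R^{-1}Y)\le\eps\sigma/2 .
\]
These distances are $1$-Lipschitz in $q$ and the disc is compact. So for all large $R$ they are at most $\eps\sigma$ on the whole disc. Multiplying by $R=1/(\sigma r)$, we obtain
\[
R\eta(0)+(V^\perp\cap B_{1/r})\subset Y(\eps/r)
\]
for all small $r$.
\end{proof}

\section{Loose ends}\label{sec:loose}

\subsection{Theorem \ref{thm:main} is sharp}
\begin{proof}[Proof of Theorem \ref{thm:iff}]
Suppose there is no such $V$. Then Lemma \ref{lem:unif} applies with $I=(0,\infty)$. It gives one $\nu$ such that every scale is $\nu$-good for $(aX,bY,h)$, for all $a,b,h$. Theorem \ref{thm:main} finishes this case.

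Suppose instead that $V$ exists, and fix $h$. For $T>0$, there is a scale $r$ at which $X$ is not $h/(2T)$-porous along $V$. With $a=T/r$, the set $(aX)(h)$ contains a translate of
\[
E_T=(V\cap B_T)+(V^\perp\cap B_{h/2}).
\]
Similarly, some $(bY)(h)$ contains a translate of $E_T'=(V\cap B_{h/2})+(V^\perp\cap B_T)$. Translating the sets does not change the operator norm, so $\omega(h)\ge\|1_{E_T'}\mc F_h1_{E_T}\|_{2\to2}$.

Choose unit vectors $f_1\in L^2(V)$ and $f_2\in L^2(V^\perp)$ such that $\mc F_hf_1$ and $f_2$ are supported in $B_{h/2}$. Let $f=f_1\otimes f_2$. As $T\to\infty$, we have $1_{E_T}f\to f$ and $1_{E_T'}\mc F_hf\to\mc F_hf$ in $L^2$. Thus $\omega(h)=1$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:dim}}
Let $\nu\le1/2$, $r\in[h/\nu,\nu]$ and $k=\dim V$. Suppose that $X$ is not $\nu$-porous along $V$ at scale $r$. Then some disc $x+(V\cap B_r)$ lies within $\nu r$ of $X\cap(x+B_{2r})$. So the disc is covered by $C_0(2/\nu)^{\delta_X}$ balls of radius $2\nu r$. Comparing $k$-dimensional volumes gives $1\le C_0(2/\nu)^{\delta_X}(2\nu)^k$. If $k>\delta_X$, this is false once $\nu$ is small in terms of $d,\delta_X,C_0$.

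The same argument applies to $Y$ and $V^\perp$ at the scale $h/r\in[h/\nu,\nu]$. For every $V$, either $\dim V\ge\lfloor\delta_X\rfloor+1$ or $\dim V^\perp\ge d-\lfloor\delta_X\rfloor\ge\lfloor\delta_Y\rfloor+1$. So for a suitable $\nu$, all scales in $[h/\nu,\nu]$ are $\nu$-good. For small $h$, Theorem \ref{thm:main} applies with $\theta=1/2$. \qed

\subsection{Proof of Corollary \ref{cor:disc}}
Transference arguments like the one for (a) appear in \cite[Proposition 5.8]{DJ2} and \cite[Appendix B]{C1}.

\textbf{Part (a).} Let $X,Y$ be the drawings. Fix a smooth $\psi\ge0$ supported in $B_{1/(10d)}$ with $\int\psi=1$. Then $|\hat\psi|\ge1/2$ on $[-1,1]^d$. Let $\chi$ be the Schwartz function with $\hat\chi=\psi$. Given $g$ supported in $\mc X$, extend $g$ and $\mc Fg$ periodically to $\Z^d$, and set
\[
f(t)=\sum_{x\in\Z^d}g(x)\chi(x/N)\psi(Nt-x).
\]
The summands have disjoint supports contained in $X(h)$. Since $\chi$ decays rapidly, $\|f\|_2^2\lesssim N^{-d}\|g\|_{\ell^2(\Z_N^d)}^2$. Poisson summation gives
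\[
\hat f(\xi)=N^{-d/2}\,\hat\psi(\xi/N)\sum_{y\in\Z^d}\mc Fg(y)\,\psi(\xi-y).
\]
These summands also have disjoint supports. Keeping only those $y\in\{0,\dots,N-1\}^d$ that represent points of $\mc Y$, we find
\[
\|1_{Y(h)}\mc F_hf\|_2^2\gtrsim N^{-d}\|1_{\mc Y}\mc Fg\|_{\ell^2(\Z_N^d)}^2 .
\]
So $\|1_{\mc Y}\mc F1_{\mc X}\|_{2\to2}\lesssim_d\|1_{Y(h)}\mc F_h1_{X(h)}\|_{2\to2}$, and Theorem \ref{thm:main} applies.

\textbf{Part (b).} View $\mb X,\mb Y$ as periodic subsets of $\R^d$. Suppose that $\mb X$ contains no translate of $V$. The open sets
\[
\{x\in\T^d:\dist(x+v,\mb X)>1/T\text{ for some }v\in V\cap B_T\},\qquad T\ge1,
\]
increase and cover $\T^d$. So one of them is all of $\T^d$; fix this $T$. Given $r\le1$, choose $k\ge0$ with $T\le M^kr<MT$. For any $x$ there is $v\in V\cap B_T$ with $\dist(M^kx+v,\mb X)>1/T$. Since $M^k\mb X\subset\mb X$,
\[
\dist(x+M^{-k}v,\mb X)\ge M^{-k}/T\ge r/(MT^2),\qquad|M^{-k}v|\le r .
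\]
Thus $\mb X$ is porous along $V$ at all scales $r\le1$, with one constant. The same reasoning applies to $\mb Y$.

If there is no orthogonal pair, Lemma \ref{lem:unif} with $I=(0,1]$ now gives a uniform $\nu$. The drawings of $X_N,Y_N$ lie within $\sqrt d/N$ of $\mb X,\mb Y$. So all but $O(1)$ dyadic scales in $[1/N,1]$ are $\nu/2$-good for them, and (a) applies.

Conversely, suppose that $p+V\subset\mb X$ and $q+V^\perp\subset\mb Y$. The closure of the image of $V$ in $\T^d$ is the image of a rational subspace $V_1\supset V$. Then $p+V_1\subset\mb X$ and $q+V_1^\perp\subset\mb Y$. A basis of $V_1\cap\Z^d$ extends to a basis of $\Z^d$. Passing to the dual basis shows that the images $H,H'$ of $V_1\cap\Z^d$ and $V_1^\perp\cap\Z^d$ in $\Z_N^d$ are each other's annihilators. Rounding $Np$ and $Nq$ to integer points shows that $X_N$ contains a coset of $H$ and $Y_N$ contains a coset of $H'$. Hence a translated and modulated copy of $1_H$ is supported in $X_N$ and has Fourier support in $Y_N$. \qed

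\subsection{FUP implies a spectral gap}
We prove Theorem \ref{thm:gap} using the following result.

\begin{theorem}[{\cite[Theorem 3]{DZ}}]\label{thm:DZ}
For $\chi\in C_0^\infty(\mathbb S^d\times\mathbb S^d)$ supported away from the diagonal, let
\[
\mc B_\chi f(x)=(2\pi h)^{-d/2}\int_{\mathbb S^d}|x-y|^{2i/h}\chi(x,y)f(y)\,dy .
\]
Suppose there are $\beta>0$ and $\rho\in(0,1)$ such that, for every $\chi$ and $C_1$,
\[
\|1_{\Lambda(C_1h^\rho)}\mc B_\chi1_{\Lambda(C_1h^\rho)}\|_{2\to2}\lesssim_{\chi,C_1}h^\beta .
\]
Then for each $\eps>0$ there are finitely many resonances with $\operatorname{Im}\lambda>-\beta+\eps$.
\end{theorem}

Put $k=\lceil d/2\rceil$. Identify $\mathbb S^d$ with $\R^d\cup\{\infty\}$ by stereographic projection from a point outside $\Lambda$, so that $\Lambda$ is a compact subset of $\R^d$.

\begin{lemma}\label{lem:limit}
There is $\nu>0$ such that, for every M\"obius transformation $g$, the set $g\Lambda\cap\R^d$ is $\nu$-porous along every subspace of dimension at least $k$, at every scale.
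\end{lemma}

\begin{proof}
It suffices to treat dimension $k$. Suppose that $\nu=n^{-2}$ fails for every $n$. Composing with similarities, we get a fixed $k$-dimensional $V$ and M\"obius maps $g_n$ such that every point of $V\cap B_n$ is within $1/n$ of $g_n\Lambda$.

Let $e\in V$ be a unit vector. In the upper half space model, the geodesic joining $\pm e$ passes through $o=(0,1)$. So $g_n^{-1}o$ stays within bounded distance of the convex hull of $\Lambda$. The group $\Gamma$ preserves $\Lambda$ and acts cocompactly on this hull. After composing $g_n$ on the right with an element of $\Gamma$, we may therefore assume that $g_n^{-1}o$ is bounded. A subsequence of $g_n$ then converges to some $g$, and $g\Lambda\supset V\cup\{\infty\}$. So $\Lambda$ contains a round $k$-sphere, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We linearize the phase as in \cite[\S4]{BD}. In stereographic coordinates, chordal distance is Euclidean distance times a function of $x$ and a function of $y$. These factors only contribute unimodular multipliers to $\mc B_\chi$. So it suffices to consider
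\[
Tf(x)=h^{-d/2}\int e^{2\pi i\Phi(x,y)/h}b(x,y)f(y)\,dy,\qquad\Phi(x,y)=\pi^{-1}\log|x-y|,
\]
with $b\in C_0^\infty(\R^{2d}\setminus\{x=y\})$. Let $X=\Lambda(h^{3/4})$. We show that $\|1_XT1_X\|\lesssim_bh^\beta$ for small $h$, with $\beta$ independent of $b$. Theorem \ref{thm:DZ} then applies with $\rho=4/5$.

Choose $0\le\psi\le1$ equal to $1$ on $X$ and supported in $\Lambda(2h^{1/3})$, with $\partial^\mu\psi=O(h^{-|\mu|/3})$. It is enough to bound $1_XT\psi$. The kernel of $T\psi^2T^*$ is
\[
h^{-d}\int e^{2\pi i(\Phi(x,y)-\Phi(x',y))/h}\,b(x,y)\overline{b(x',y)}\,\psi(y)^2\,dy .
\]
On the support of the amplitude, all $y$-derivatives of $\Phi(x,y)-\Phi(x',y)$ are $O(|x-x'|)$, and its gradient has length
\[
\frac{|x-x'|}{\pi|x-y||x'-y|}\gtrsim|x-x'| .
\]
Each integration by parts gains $h^{2/3}/|x-x'|$. So the kernel is $O(h^\infty)$ when $|x-x'|\ge h^{1/2}$. Tile $\R^d$ by cubes $Q$ of side $h^{1/2}$. In $1_XT\psi^2T^*1_X$ only equal or adjacent cubes contribute more than $O(h^\infty)$, so
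\begin{equation}\label{eq:orth}
\|1_XT\psi\|^2\le3^d\max_Q\|1_{X\cap Q}T\psi\|^2+O(h^\infty).
\end{equation}

Fix $Q$ with center $x_0$, and write $x=x_0+h^{1/2}s$ with $s\in[-1,1]^d$. If $b(x,y)\ne0$, then $y$ lies in an annulus $c\le|y-x_0|\le C$ with $c,C$ depending only on $b$. On this annulus Taylor's theorem gives
\[
\Phi(x,y)=\Phi(x_0,y)-(x-x_0)\cdot\kappa(y)+h\,\Theta(s,y),\qquad\kappa(y)=\frac{y-x_0}{\pi|y-x_0|^2},
\]
where all $s$-derivatives of $\Theta$ are bounded uniformly in $h$ and $Q$. Multiply $e^{2\pi i\Theta}b$ by a cutoff in $s$ and expand in Fourier series. For $x\in Q$ this gives
\[
e^{2\pi i\Theta(s,y)}b(x,y)=\sum_{m\in\Z^d}e^{\pi im\cdot s}b_m(y),\qquad\sum_m\|b_m\|_\infty\lesssim_b1,
\]
with each $b_m$ supported in the annulus.

In each term substitute $\xi=\kappa(y)$. Near the annulus, $\kappa$ is bi-Lipschitz with constants depending only on $b$. With $\Lambda'=\kappa(\Lambda)\cap\R^d$ we obtain
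\begin{equation}\label{eq:lin}
\|1_{X\cap Q}T\psi\|\lesssim_b\|1_X\mc F_h1_{\Lambda'(C'h^{1/3})}\|=\|1_{\Lambda'(C'h^{1/3})}\mc F_h1_X\| .
\end{equation}

The map $\kappa$ is M\"obius, so Lemma \ref{lem:limit} applies to both $\Lambda$ and $\Lambda'$. For every subspace $V$, one of $V,V^\perp$ has dimension at least $k$. Hence every scale
\[
2h^{3/4}/\nu\le r\le\nu h^{2/3}/(2C')
\]
is $\nu/2$-good for $(X,\Lambda'(C'h^{1/3}),h)$. For small $h$ this range contains at least $\frac1{20}\log_2(1/h)$ dyadic scales. Theorem \ref{thm:main} bounds \eqref{eq:lin} by $O(h^\beta)$, with $\beta$ depending only on $d$ and $\nu$. Together with \eqref{eq:orth}, this completes the proof.
\end{proof}

\end{document}
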